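\documentclass[a4paper,11pt,DIV=11,headings=small,abstract=true]{scrartcl}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\drm}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Cobs}{C_{\mathrm{obs}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Uncertainty relations and sharp geometric conditions for observability without ellipticity in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

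\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a polynomial on $\R^2$ with $\re P\ge 0$, and let $b\ge0$ be bounded and uniformly continuous. We study final state observability for
\[
 \dot u(t)=-P(D)u(t),\quad u(0)=u_0\in L_2(\R^2),
\]
when only $bu$ is measured. Neither ellipticity of $P$ nor periodicity of $b$ is assumed. For homogeneous $P$ of degree at least two, observability holds if and only if $b$ is thick and has positive lower averages along the characteristic lines. This covers the hyperbolic Schr\"odinger equation and the linear Zakharov--Kuznetsov equation. We also give a necessary and sufficient condition for arbitrary purely imaginary $P$. The main tool is a Logvinenko--Sereda theorem for unbounded spectra with algebraic boundary, in which the rectangles contained in the spectrum replace its diameter. Finally, we determine all $P$ that are null-controllable from every thick weight in every time, together with the optimal order of the control cost.
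\end{abstract}

\section{Introduction}
Let $P\colon\R^2\to\mathbb C$ be a non-constant polynomial with $\re P\ge0$, let $D=-\ii\nabla$, and let $S_t=\e^{-tP(D)}$ be the associated contraction semigroup on $L_2(\R^2)$. A \emph{weight} is a uniformly continuous function $b\colon\R^2\to[0,1]$. The system
\begin{equation}\label{eq:system}
 \dot u(t)=-P(D)u(t),\quad t\in(0,T],\quad u(0)=u_0,
\end{equation}
is called \emph{observable from $b$ in time $T$} if there is $\Cobs>0$ such that
\begin{equation}\label{eq:obs}
 \|S_Tu_0\|_{L_2(\R^2)}\le \Cobs\|bS_{(\cdot)}u_0\|_{L_2((0,T)\times\R^2)}\quad\text{for all } u_0\in L_2(\R^2).
\end{equation}
We ask which pairs $(P,b)$ have this property.

For strongly elliptic symbols the answer is known in every dimension. The heat equation is observable from a measurable set exactly when the set is thick \cite{EV18,WWZZ19}. The same holds for strongly elliptic operators of higher order, also in $L_p$ \cite{GST20,BGST}. Radial multipliers with weak dissipation are treated in \cite{AM,AK}. These results use that the frequencies which are not yet damped form a bounded set, to which the Logvinenko--Sereda theorem \cite{LS74,Kov01} applies.

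Much less is known if this set is unbounded. For the Schr\"odinger equation, thickness is the exact condition on the line \cite{MPS21,HWW22}. In higher dimension periodic open sets suffice \cite{Wun17,Tau23}, as do sets with the geometric control condition, see \cite{GJM22,MPS21}. Green and Kleinhenz \cite{GK26} weaken both assumptions, and they characterize the weights that observe fractional Schr\"odinger equations of order in $[1,2)$. All these symbols are radial. For non-elliptic symbols, work has concentrated on tori. There an indefinite Hessian can obstruct observability \cite{AFM15}, and for the Kadomtsev--Petviashvili equation the orientation of a control strip matters \cite{RS20}; see \cite{CKP} for the Zakharov--Kuznetsov equation. As far as we know, it has remained open what replaces thickness on the whole space when ellipticity is dropped.

A standard route to \eqref{eq:obs} combines an uncertainty relation with an exponentially small bound on the remaining frequencies \cite{LR95,Mil10,GST20}. For \eqref{eq:system} the relevant frequency sets are
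\begin{equation}\label{eq:sigma}
 \Sigma_{\tau,\lambda}=\{\zeta\in\R^2\colon |P(\zeta)-\ii\tau|\le\lambda\},\qquad \tau\in\R,\ \lambda>0.
\end{equation}
They may be unbounded, thin, curved and singular, and the uncertainty relation has to be uniform in $\tau$. Without periodicity of $b$, Floquet theory is not available.

This paper answers the question in the plane. In Section~\ref{sec:UR} we prove an uncertainty relation for all spectra bounded by an algebraic curve of given degree. In Section~\ref{sec:geo} we deduce necessary and sufficient conditions on $b$, both for homogeneous symbols and for all conservative equations. In Section~\ref{sec:cost} we pass to null-controllability, classify the symbols for which every thick weight suffices, and compute the order of the cost of fast controls.

\section{An uncertainty relation for spectra with algebraic boundary}\label{sec:UR}
Points are written $z=(x,y)$ and frequencies $\zeta=(\xi,\eta)$. We abbreviate $\|f\|=\|f\|_{L_2(\R^2)}$ and $\|f\|_F=\|f\|_{L_2(F)}$. The Fourier transform is unitary, and $\spec f$ is the support of $\hat f$. We put $E^r=E+[-r,r]^2$. The \emph{density} of a set on a segment or rectangle is the proportion of length or area that it covers.

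\begin{definition}
A closed set $\Sigma\subset\R^2$ has \emph{degree at most $m$} if $\partial\Sigma$ lies in the zero set of a nonzero real polynomial of degree at most $m$. A Borel set $E\subset\R^2$ is \emph{$(\gamma,L)$-thick} if it has density at least $\gamma$ on every axis-parallel square of side $L$. It is \emph{$(\gamma,\ell)$-adapted to $\Sigma$} if the following holds. Whenever $\Sigma$ contains a rectangle, of any orientation, with sides $\ell$ and $w>0$, the set $E$ has density at least $\gamma$ on every segment of length $\ell/w$ parallel to the side of length $w$.
\end{definition}

\begin{theorem}\label{thm:UR}
For all $m\in\N$, $\gamma\in(0,1]$ and $L,r>0$ there is $C>0$ with the following property. Let $\ell\ge1$, let $\Sigma$ have degree at most $m$, and let $E$ be $(\gamma,L)$-thick and $(\gamma,\ell)$-adapted to $\Sigma$. Then
\[
 \|f\|\le \e^{C\ell}\|f\|_{E^r}\quad\text{for all } f\in L_2(\R^2)\text{ with }\spec f\subset\Sigma .
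\]
\end{theorem}

\begin{remark}
\begin{enumerate}[(a),wide]
\item If $\Sigma$ contains no segment of length $\ell$, then every set is adapted to it. Thus the longest chord of $\Sigma$ takes the role that the diameter has in Theorem~\ref{thm:LS} below. Squares of side $\ell/2$ show that the linear dependence of the exponent on $\ell$ is optimal.
\item The closest earlier results concern finite unions of boxes \cite{Kov01} and annuli \cite{GJM22,GK26}. For annuli, densities on dual rectangles already appear in \cite{GK26}. As in the latter two papers, we observe on a neighbourhood of $E$.
\item We do not treat $r=0$, and we do not treat dimensions above two. The proof uses that a plane algebraic curve is, off a finite set, either straight or strictly curved. Surfaces admit intermediate cases.
\end{enumerate}
\end{remark}

The proof needs three classical tools. The first is taken from \cite{LS74,Kov01}.

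\begin{theorem}[Logvinenko--Sereda, Kovrijkine]\label{thm:LS}
If $E$ is $(\gamma,L)$-thick and $\spec f\subset[-B,B]^2$, then $\|f\|\le \e^{C(1+B)}\|f\|_E$, where $C$ depends only on $\gamma$ and $L$.
\end{theorem}

The second is a local version along lines. The argument by Taylor's formula and Remez's inequality is standard, see for instance \cite{Mar26}.

\begin{lemma}\label{lem:lines}
For $\gamma\in(0,1]$ there is $K=K(\gamma)\ge1$ with the following property. Let $v\in\R^2\setminus\{0\}$ and $B,H>0$, and suppose that $\{\zeta\cdot v\colon\zeta\in\spec f\}$ lies in an interval of length $B$. Let $F,U$ be Borel sets such that every point of $U$ lies on a segment $z+[0,H]v$ on which $F$ has density at least $\gamma$. Then
\[
 \|f\|_U\le 2\e^{Kn}\|f\|_F+2\e^{-n}\|f\|\quad\text{for all integers } n\ge KBH .
\]
\end{lemma}
\begin{proof}
By Fubini's theorem and a modulation, it suffices to consider $f\in L_2(\R)$ with spectrum in $[-B,B]$. Let $J$ be an interval of length $H$ with $|F\cap J|\ge\gamma H$. Let $p$ be the Taylor polynomial of $f$ of degree $n-1$ at an endpoint of $J$. Then $\|f-p\|_J\le (H^n/n!)\|f^{(n)}\|_J$. Remez's inequality \cite{BE95} and Chebyshev's inequality give $\|p\|_J\le A^n\|p\|_{F\cap J}$ with $A=A(\gamma)\ge1$. Hence
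\[
 \|f\|_J\le A^n\|f\|_{F\cap J}+2(A\e H/n)^n\|f^{(n)}\|_J .
\]
A finite family of intervals has a subfamily with the same union and overlap at most two. We sum over such subfamilies, use $\|f^{(n)}\|\le B^n\|f\|$, and take $K=2A\e^2$.
\end{proof}

The third is the finite form of Brown's lemma \cite{Bro71}.

\begin{lemma}\label{lem:brown}
Let $M\in\N$ and $N\colon\N\to\N$. There is $W\in\N$ such that every $M$-colouring of $W$ consecutive integers has the following property. For some $p\le W$ there are a block of $N(p)$ consecutive integers and a colour that occurs among any $p$ consecutive members of the block.
\end{lemma}
\begin{proof}
Take $W_1=N(1)$ and $W_M=\max\{N(W_{M-1}),W_{M-1}\}$. Either the last colour occurs among any $W_{M-1}$ consecutive integers, or some $W_{M-1}$ consecutive integers use only $M-1$ colours.
\end{proof}

We shall argue by contradiction, with a sequence of scales $R=R_j\to\infty$. The index $j$ is often suppressed. Statements are meant for large $j$, and we pass to subsequences freely.

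A sequence $(f,E)=(f_j,E_j)$ with $f_j\ne0$ is \emph{invisible} if there are $\gamma,L,r,c>0$ such that
\[
 E_j\text{ is $(\gamma,L)$-thick},\qquad \spec f_j\subset[-LR,LR]^2,\qquad \|f_j\|_{E_j^r}\le \e^{-cR}\|f_j\|.
\]
This property is preserved by modulations with frequency $O(R)$, and by linear changes of variables that are bounded together with their inverses. Let $Z(f)$ be the set of accumulation points of sequences $\zeta_j/R_j$ with $\zeta_j\in\spec f_j$. We call $\zeta_0$ a \emph{peak} of $f$ if, for some $\varepsilon_j\to0$,
\[
 \|\hat f_j\|_{B(R\zeta_0,\varepsilon_jR)}\ge \e^{-\varepsilon_jR}\|f_j\|.
\]
Peaks belong to $Z(f)$. Every invisible sequence has a peak along a subsequence, since its spectrum is covered by $O(R^2)$ unit discs.

To localize in frequency we use iterated convolutions of intervals, as in \cite[Section~1.3]{Hor83}. For $\sigma,s>0$ put
\[
 \chi_{\sigma,s}(t)=\Bigl(\frac{\sin(\e t/\sigma R)}{\e t/\sigma R}\Bigr)^n,\qquad n=\lfloor s\sigma R/\e\rfloor .
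\]
This is the Fourier multiplier given by convolution with a probability density on $[-s,s]$. Therefore
\begin{equation}\label{eq:local}
 \|\chi_{\sigma,s}(D_x)f\|_F\le\|f\|_{F+[-s,s]\times\{0\}},
\end{equation}
and likewise for $D_y$. Moreover,
\begin{equation}\label{eq:chi}
 |\chi_{\sigma,s}(t)|\le \e^{1-s\sigma R/3}(\sigma R/|t|)^n\ \text{ for }|t|\ge\sigma R,\qquad \chi_{\sigma,s}(t)\ge \e^{-o(R)}\ \text{ for } t=o(R).
\end{equation}

\begin{lemma}\label{lem:loc}
Let $(f,E)$ be invisible with peak $\zeta_0$, and let $\sigma>0$. Then there is an invisible sequence $(g,E)$ with peak $\zeta_0$ and $\spec g\subset\spec f\cap R(\zeta_0+[-\sigma,\sigma]^2)$.
\end{lemma}
\begin{proof}
Assume $\zeta_0=0$. Put $\chi=\chi_{\sigma,r/2}$ and $g=\1_{[-\sigma R,\sigma R]^2}(D)\chi(D_x)\chi(D_y)f$. By \eqref{eq:chi}, $0$ is a peak of $g$ and $\|g\|\ge\e^{-o(R)}\|f\|$. By \eqref{eq:local} and \eqref{eq:chi}, $\|g\|_{E^{r/2}}\le\e^{-c'R}\|f\|$ for some $c'>0$.
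\end{proof}

The first main step excludes curved spectra.

\begin{proposition}\label{prop:curved}
No invisible sequence $(f,E)$ has a peak near which $Z(f)$ is contained in a smooth curve with nonvanishing curvature.
\end{proposition}
\begin{proof}
Suppose otherwise. After a modulation, a rotation and Lemma~\ref{lem:loc}, the peak is $0$, $\|f\|=1$, and $\xi^2/\kappa\le|\eta|\le\kappa\xi^2$ on $Z(f)$ for some $\kappa\ge1$. For fixed $\sigma,\delta>0$, the points of $\spec f$ then satisfy
\begin{equation}\label{eq:parab}
 |\xi|\le\sigma R\ \Rightarrow\ |\eta|\le2\kappa\sigma^2R,\qquad\qquad |\eta|\le\delta R\ \Rightarrow\ |\xi|\le2\sqrt{\kappa\delta}\,R .
\end{equation}

\emph{Step 1: spreading in the vertical direction.} Fix $\rho\in(0,1]$ and $H,s,c>0$. Suppose that $\spec g\subset\spec f$, $\|g\|\le1$, and that $g$ has norm $O(\e^{-cR})$ on $F+[-s,s]\times\{0\}$. Let $U$ be covered by vertical segments of length $H$ on which $F$ has density at least $\rho$. We claim that for all sufficiently small $\sigma$,
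\begin{equation}\label{eq:vertical}
 \|\chi_{\sigma,s}(D_x)g\|_U=O(\e^{-\theta R}),\qquad \theta=\frac{s\sigma}{8K(\rho)} .
\end{equation}
Write $K=K(\rho)$ and take $\sigma\le\min\{3c/s,\ s/(32K^2\kappa H)\}$. Truncating $\chi_{\sigma,s}(D_x)g$ to $|\xi|\le\sigma R$ changes it by $O(\e^{-s\sigma R/3})$. The truncated function has norm $O(\e^{-s\sigma R/3})$ on $F$. By \eqref{eq:parab}, its vertical frequencies lie in an interval of length $4\kappa\sigma^2R$. Lemma~\ref{lem:lines} with $n=\lceil\theta R\rceil$ gives \eqref{eq:vertical}.

\emph{Step 2: colouring.} We may assume $L=Mr$ with $M\in\N$. Tile the plane by cells of side $L$, and each cell by $M^2$ squares of side $r$. In each cell choose a square that meets $E$; it is contained in $E^r$. Let $I$ be the middle half of its projection to the $x$-axis. The position of $I$ within the cell is the \emph{colour} of the cell, so there are $M$ colours.

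For $p\in\N$, a \emph{$p$-run} is a block of at least $p$ consecutive cells in one column, together with a colour $I$ that occurs among any $p$ consecutive cells of the block. Let $J$ denote the projection of the block to the $y$-axis. Put $s_p=2^{-p-2}r$. Step~1, with $\rho=r/(pL)$ and $H=pL$, provides $\sigma_p,\theta_p>0$ such that
\[
 f_p=\chi_{\sigma_p,s_p}(D_x)f
\]
has norm $O(\e^{-\theta_pR})$ on the union of the sets $I\times J$ over all $p$-runs. Note that $\theta_p$ does not depend on the length of the runs.

\emph{Step 3: spreading in the horizontal direction.} Let $K'=K(r/(6L))$. Choose $\delta_p>0$ with $12K'L\sqrt{\kappa\delta_p}\le\theta_p/(2K')$, and put
\[
 t_p=3\theta_p/\delta_p,\qquad g_p=\chi_{\delta_p,t_p}(D_y)f_p .
\]
Choose an integer $N(p)\ge p$ with $N(p)L\ge2t_p+1$. For a $p$-run of $N(p)$ cells, let $J'$ be the middle unit interval of $J$. Let $X$ be the $x$-projection of its column, tripled about its centre.

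By \eqref{eq:local}, $g_p$ has norm $O(\e^{-\theta_pR})$ on the union of the sets $I\times J'$. Truncating $g_p$ to $|\eta|\le\delta_pR$ changes it by $O(\e^{-\theta_pR})$. By \eqref{eq:parab}, this truncation confines the spectrum to $|\xi|\le2\sqrt{\kappa\delta_p}R$. We apply Lemma~\ref{lem:lines} horizontally, with $H=3L$ and $n=\lceil\theta_pR/(2K')\rceil$. It shows that $g_p$ has norm $O(\e^{-\theta_pR/(2K')})$ on the union of the sets $X\times J'$.

\emph{Step 4: covering the plane.} Let $W$ be given by Lemma~\ref{lem:brown} for $M$ and $N$, and put $t_*=\sum_{p\le W}t_p$. Cut each column into towers of $W$ cells. Let $U_p$ be the union of the towers that contain a $p$-run of $N(p)$ cells. Then $U_1,\dots,U_W$ cover $\R^2$.

We apply Step~1 to $g_p$, with $s=r/4$, $H=WL+2t_*$ and $\rho=1/H$. This gives one $\sigma>0$ such that, for each $p\le W$, the function $\chi_{\sigma,r/4}(D_x)g_p$ has exponentially small norm on $U_p+[-r/4,r/4]\times[-t_*,t_*]$. The function
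\[
 h=\chi_{\sigma,r/4}(D_x)\prod_{p\le W}\chi_{\sigma_p,s_p}(D_x)\chi_{\delta_p,t_p}(D_y)\,f
\]
is the convolution of $\chi_{\sigma,r/4}(D_x)g_p$ with a probability measure on $[-r/4,r/4]\times[-t_*,t_*]$. Hence $\|h\|_{U_p}$ is exponentially small for each $p\le W$, and so is $\|h\|$. But $0$ is a peak of $f$, so \eqref{eq:chi} gives $\|h\|\ge\e^{-o(R)}$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:line}
Let $(f,E)$ be invisible with $Z(f)\subset\{Q=0\}$, where $Q\ne0$ is a real polynomial. Then, along a subsequence, there is an invisible sequence $(g,E)$ with $\spec g\subset\spec f$ and with a peak $\zeta_0$ such that
\[
 Q=A^\mu G,\qquad A(\zeta_0)=0,\qquad G(\zeta_0)\ne0 .
\]
Here $A$ is a non-constant affine function, $G$ is a polynomial, and $\mu\ge1$.
\end{proposition}
\begin{proof}
Factor $Q$ into real irreducible polynomials. Call a zero of $Q$ \emph{exceptional} if two distinct factors vanish there, if it is a singular point of a factor, or if it is a point of zero curvature of a nonlinear factor. By B\'ezout's theorem there are finitely many exceptional points. For the last kind, note that an irreducible polynomial whose zero set contains a segment is linear. By Proposition~\ref{prop:curved}, it suffices to produce a peak that is not exceptional.

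By Lemma~\ref{lem:loc} and a translation of $Q$, we may assume that $\spec f\subset[-R,R]^2$ and that $Z(f)$ contains no exceptional point other than possibly $0$. We may also assume $\|f\|=1$ and $\|f\|_{E^r}\le\e^{-cR}$. Let $C$ be the constant of Theorem~\ref{thm:LS}. Fix $\varepsilon\in(0,1)$ with $C\varepsilon\le c/4$, and put $f^0=\1_{[-\varepsilon R,\varepsilon R]^2}(D)f$. Then
\[
 1-\|f-f^0\|\le\|f^0\|\le\e^{C+cR/4}\bigl(\e^{-cR}+\|f-f^0\|\bigr),
\]
and therefore $\|f-f^0\|\ge\e^{-cR/2}$.

Let $q(\zeta)=(\sin^2\xi+\sin^2\eta)/2$. Put $g=q(D/R)^nf$ with $n=\lfloor\theta R\rfloor$, where $0<\theta\le r/4$ and $\theta\log(4/\varepsilon^2)\le c/4$. The operator $q(D/R)^n$ is a combination of translations by at most $2n/R\le r/2$, and the moduli of its coefficients sum to at most one. Hence $\|g\|_{E^{r/2}}\le\e^{-cR}$. On the other hand, $q\ge\varepsilon^2/4$ on $[-1,1]^2\setminus(-\varepsilon,\varepsilon)^2$, so $\|g\|\ge\e^{-3cR/4}$. Thus $(g,E)$ is invisible. Since $q(\zeta)\le|\zeta|^2$, the point $0$ is not a peak of any subsequence of $g$. Any peak of $g$ is therefore as required.
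\end{proof}

It remains to exclude straight lines. For this we follow the Newton--Puiseux algorithm and blow up the spectrum transversally to the line. A \emph{configuration} consists of an invisible sequence $(f,E)$, closed sets $\Sigma_j$, and real polynomials $F_j$ of degree at most $m$, with the following properties.
\begin{enumerate}[(C1)]
\item $\spec f_j\subset R_j\Sigma_j$, $\ \partial\Sigma_j\subset\{F_j=0\}$, and $F_j\to Q\neq0$.
\item The supremum of the radii of the discs contained in $\Sigma_j$ tends to zero.
\item There are $\gamma,L>0$ such that the following holds for each $c>0$ and all large $j$. Suppose that $\Sigma_j$ contains a parallelogram $\{|\xi-\xi_0|\le c,\ |\eta-\alpha-\beta\xi|\le w\}$ with $|\beta|\le1$ and $w>0$. Then $E_j$ has density at least $\gamma$ on every segment parallel to $(-\beta,1)$ of height at least $\max\{c/w,L\}$.
\end{enumerate}
Properties (C1) and (C2) imply $Z(f)\subset\{Q=0\}$. Indeed, if $Q(\zeta)\ne0$, then a fixed disc about $\zeta$ misses $\partial\Sigma_j$. It cannot lie inside $\Sigma_j$, so it misses $\Sigma_j$.

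We say that the configuration has \emph{order $\mu\ge1$} if $f$ has a peak $\zeta_0$ on a line $\eta=\alpha+\beta\xi$ with $|\beta|<1$, such that $Q=(\eta-\alpha-\beta\xi)^\mu G$ with $G(\zeta_0)\ne0$.

\begin{proposition}\label{prop:newton}
There is no configuration of any order $\mu\ge1$.
\end{proposition}
\begin{proof}
Take a configuration of minimal order $\mu$. We may assume $\zeta_0=0$, so that $\alpha=0$. Replacing $E_j$ by a small neighbourhood, we may also assume that $E_j$ is open.

\emph{Step 1: the blow-up.} Let $\mathcal N\subset\R\times(-1,1)$ be a compact neighbourhood of $(0,\beta)$ that contains the parameters of no other line in $\{Q=0\}$. For $(\alpha',\beta')\in\mathcal N$ write
\[
 F_j(\xi,\alpha'+\beta'\xi+\eta)=\sum_kF_{j,k}^{\alpha',\beta'}(\xi)\,\eta^k,
 \qquad
 \delta_j=\min_{(\alpha',\beta')\in\mathcal N}\ \max_{k<\mu}\ \sup_{|\xi|\le1}\bigl|F_{j,k}^{\alpha',\beta'}(\xi)\bigr|^{1/(\mu-k)} .
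\]
Let $(\alpha_j,\beta_j)$ be a minimizer, and denote the corresponding coefficients by $F_{j,k}$. Testing with $(0,\beta)$ shows that $\delta_j\to0$. By the choice of $\mathcal N$, it follows that $(\alpha_j,\beta_j)\to(0,\beta)$. Hence $F_{j,\mu}\to G_0$, where $G_0(\xi)=G(\xi,\beta\xi)$.

Choose $\sigma\in(0,1)$ small, so that in particular $G_0\ne0$ on $[-\sigma,\sigma]$, and then choose $C_0$ large. Then the term $F_{j,\mu}(\xi)\eta^\mu$ strictly dominates the sum of all other terms when $|\xi|\le\sigma$ and $C_0\delta_j<|\eta|\le\sigma$. Thus the two connected regions
\[
 \{|\xi|\le\sigma,\ \ C_0\delta_j<\pm(\eta-\alpha_j-\beta_j\xi)\le\sigma\}
\]
miss $\partial\Sigma_j$. By (C2) they miss $\Sigma_j$. After an application of Lemma~\ref{lem:loc} we therefore have
\begin{equation}\label{eq:strip}
 \spec f_j\subset R\,\{|\xi|\le\sigma,\ |\eta-\alpha_j-\beta_j\xi|\le C_0\delta_j\}.
\end{equation}
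In particular $\delta_j>0$. Define
\[
 \Sigma_j'=\{(\xi,\eta)\colon(\xi,\alpha_j+\beta_j\xi+\delta_j\eta)\in\Sigma_j\},\qquad
 F_j'(\xi,\eta)=\delta_j^{-\mu}F_j(\xi,\alpha_j+\beta_j\xi+\delta_j\eta).
\]
Along a subsequence, $F_j'$ converges to a polynomial $Q'$ of degree $\mu$ in $\eta$, with leading coefficient $G_0$. In particular, no vertical line in $\{Q'=0\}$ meets $\{|\xi|\le\sigma\}$.

Every non-vertical line has multiplicity less than $\mu$ in $Q'$. Otherwise we would have $Q'=G_0(\xi)(\eta-\alpha'-\beta'\xi)^\mu$ for some $\alpha',\beta'$. The parameters $(\alpha_j+\delta_j\alpha',\beta_j+\delta_j\beta')\in\mathcal N$ would then give the value $o(\delta_j)$ in the definition of $\delta_j$.

\emph{Step 2: the sets $\Sigma_j'$ satisfy (C2).} Otherwise, along a subsequence, they contain squares of a fixed side $2c$. Let $\varepsilon\in(0,1)$. Then $\Sigma_j$ contains a parallelogram as in (C3), with slope $\beta_j$, half-length $\varepsilon c$ and $w=c\delta_j$. So $E_j$ has density at least $\gamma$ on all segments $z+[0,\varepsilon/\delta_j](-\beta_j,1)$. By \eqref{eq:strip} and Lemma~\ref{lem:lines} with $n=\lceil2KC_0\varepsilon R\rceil$,
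\[
 \|f\|\le2\e^{Kn}\|f\|_E+2\e^{-n}\|f\| .
\]
For small $\varepsilon$ this contradicts invisibility.

\emph{Step 3: thickening the observation set.} We modulate $f$ by $\e^{-\ii R\alpha_jy}$ and make the change of variables $(x,y)\mapsto(x+\beta_jy,y)$. This gives an invisible sequence $(\tilde f,\tilde E)$ with
\[
 \spec\tilde f\subset\{|\xi|\le\sigma R,\ |\eta|\le C_0\delta_jR\}.
\]
Let $\gamma,L,r,c$ be its constants, where $\gamma$ is also small enough for (C3). Put $\rho=r/3$ and $h=\theta/\delta_j$, with $\theta>0$ small and fixed. Tile the plane by closed rectangles $I\times J$ of width $\rho$ and height $h$. Call $I\times J$ \emph{marked} if
\[
 Y=\{y\in J\colon (3I\times\{y\})\cap\tilde E\ne\emptyset\}\quad\text{satisfies}\quad |Y|\ge\gamma h/4 .
\]
Here $3I$ denotes the concentric tripled interval. Note that $3I\times Y\subset\tilde E^r$.

We apply Lemma~\ref{lem:lines} vertically, with $K=K(\gamma/12)$, $H=3h$ and $n=\lceil6KC_0\theta R\rceil$. If $6K^2C_0\theta\le c/2$, it shows that the norm of $\tilde f$ on the union of the sets $3I\times3J$, over all marked rectangles, is exponentially small relative to $\|\tilde f\|$.

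Since $h\to\infty$, the set $\tilde E$ has density at least $\gamma/2$ on each rectangle $[x,x+L]\times J$. It therefore has this density on some vertical segment of that rectangle. So each rectangle $[x,x+L]\times J$ meets a marked rectangle of the same row.

Now replace $y$ by $\rho y/h$. The marked rectangles become squares of side $\rho$, and their union $E''$ is thick, uniformly in $j$. The function $\tilde f$ becomes a function $f''$, and $(f'',E'')$ is invisible. Properties (C1) and (C2) hold for
\[
 \Sigma_j''=\{(\xi,\theta\eta/\rho)\colon(\xi,\eta)\in\Sigma_j'\},\qquad Q''(\xi,\eta)=Q'(\xi,\rho\eta/\theta).
\]
We also take $\theta$ so small that all non-vertical lines in $\{Q''=0\}$ have slope in $(-1,1)$.

\emph{Step 4: property (C3) persists.} Consider a parallelogram in $\Sigma_j''$ with half-length $c'$, slope $|\beta''|\le1$ and thickness parameter $w''$. It comes from a parallelogram in $\Sigma_j$ with half-length $c'$, slope $\beta_j+\beta''\rho/h\in[-1,1]$ and $w=w''\rho/h$.

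Take a segment parallel to $(-\beta'',1)$ of height at least $\max\{c'/w'',8\rho/\gamma\}$. In the original variables its height is larger by the factor $h/\rho$, so (C3) applies to it. Hence the image of $\tilde E$ has density at least $\gamma$ on the segment.

Cut the segment along the rows of the tiling. The incomplete end pieces make up a proportion at most $\gamma/4$ of it. So the complete pieces on which the density is at least $\gamma/4$ make up a proportion at least $\gamma/2$. Along such a piece $x$ varies by at most $\rho$. Every square of its row that it meets is therefore marked, and the piece lies in $E''$. This proves (C3) with $\gamma/2$ in place of $\gamma$.

We have obtained a new configuration, and we apply Proposition~\ref{prop:line} to it. The resulting peak lies in $\{|\xi|\le\sigma\}$. By Step~1, the corresponding line is not vertical and has multiplicity less than $\mu$. By Step~3, its slope lies in $(-1,1)$. This contradicts the minimality of $\mu$.
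\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UR}]
If the theorem fails, there are $\ell_j,\Sigma_j,E_j,f_j$ as in its statement such that
\[
 \|f_j\|=1,\qquad \|f_j\|_{E_j^r}\le\e^{-R_j},\qquad R_j=j\ell_j .
\]

We first reduce to bounded spectra. Let $\chi=\chi_{1,r/2}$ and $\nu=\|\chi\|_{L_2(\R)}^4$. For $\zeta\in\R^2$ put $f^\zeta=\chi(D_x-\xi)\chi(D_y-\eta)f$, and let $g^\zeta$ be its truncation to the frequencies in $\zeta+[-R,R]^2$. Plancherel's theorem and \eqref{eq:chi} give, for some $c>0$,
\[
 \int\|f^\zeta\|^2\drm\zeta=\nu,\qquad \int\|f^\zeta\|_{E^{r/2}}^2\drm\zeta\le\nu\e^{-2R},\qquad \int\|f^\zeta-g^\zeta\|^2\drm\zeta\le\nu\e^{-cR}.
\]
For the second bound we apply Plancherel's theorem in $\zeta$ and use that the convolution kernel is supported in $[-r/2,r/2]^2$. Hence there are $c'>0$ and $\zeta=\zeta_j$ with $g^\zeta\neq0$ and $\|g^\zeta\|_{E^{r/2}}\le\e^{-c'R}\|g^\zeta\|$. The hypotheses are invariant under translations of $\Sigma_j$. So we may assume that $(f,E)$ is invisible, with $\spec f_j\subset\Sigma_j\cap[-R,R]^2$.

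Normalizing the polynomials that contain the boundaries of the sets $R_j^{-1}\Sigma_j$, we obtain (C1) for these sets along a subsequence.

Suppose that (C2) fails. Then, along a subsequence, $\Sigma_j$ contains axis-parallel squares of side $cR\ge\ell_j$ for some $c>0$. By adaptedness, $E_j$ has density at least $\gamma$ on all vertical segments of length $\ell_j/(cR)$. Lemma~\ref{lem:lines} with $n=\lceil2K\ell_j/c\rceil+2=o(R)$ then contradicts invisibility. So (C2) holds.

Next we apply Proposition~\ref{prop:line}, and rotate $f$, $E$ and $\Sigma$ so that the resulting line is horizontal. Adaptedness is preserved by the rotation.

It remains to check (C3). Suppose that $R^{-1}\Sigma_j$ contains a parallelogram as in (C3). For large $j$, the set $\Sigma_j$ then contains a rectangle with one side of length $\ell_j$ parallel to $(1,\beta)$ and the other of length $R\min\{w,c\}$. Thus $E_j$ has density at least $\gamma$ on all segments parallel to $(-\beta,1)$ of length
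\[
 \frac{1}{j\min\{w,c\}}\le\max\{c/w,1\}.
\]
On longer segments its density is at least $\gamma/2$. This proves (C3), and we have a contradiction to Proposition~\ref{prop:newton}.
\end{proof}

\section{Sharp geometric conditions for observability of non-elliptic operators}\label{sec:geo}
We return to the system \eqref{eq:system}. Let $m$ be the degree of $P$ and $P_m$ its principal part. The sets \eqref{eq:sigma} have degree at most $2m$.

\begin{definition}
A weight $b$ is \emph{thick} if, for some $L>0$, its averages over the axis-parallel squares of side $L$ have a positive lower bound. It \emph{controls the direction $v$} if, for some $L>0$, the same is true of its averages over the segments of length $L$ parallel to $v$. A direction $v$ is \emph{characteristic} if $v\perp e$ for a real unit vector $e$ with $P_m(e)=0$.
\end{definition}

\begin{theorem}\label{thm:suff}
Let $m\ge2$, and let $b$ be a thick weight that controls every characteristic direction. Then \eqref{eq:system} is observable from $b$ in every time. Moreover, there is $C>0$ such that one can take
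\[
 \Cobs\le\exp\bigl(CT^{-1/(m-1)}\bigr)\quad\text{for } T\in(0,1].
\]
\end{theorem}

For homogeneous symbols the next theorem is the exact converse.

\begin{theorem}\label{thm:nec}
Suppose that \eqref{eq:system} is observable from the weight $b$ in some time. Then $b$ is thick. If $P$ is constant on a line with direction $e$, then $b$ controls the direction perpendicular to $e$. In particular, if $P$ is homogeneous, then $b$ controls every characteristic direction.
\end{theorem}

\begin{example}
The hyperbolic Schr\"odinger equation $\ii\partial_tu+\partial_x\partial_yu=0$ is observable from $b$ if and only if $b$ controls both the horizontal and the vertical direction. The linear Zakharov--Kuznetsov equation $\partial_tu+\partial_x\Delta u=0$ is observable from $b$ if and only if $b$ controls the horizontal direction. Here we use that a weight which controls some direction is thick. In both cases observability then holds in every time.

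If $P_m$ has no real zero on the unit circle, the hypothesis of Theorem~\ref{thm:suff} is thickness alone. This special case includes the planar case of \cite[Question~1]{GK26}.
\end{example}

For inhomogeneous symbols, lower order terms can make the control of a characteristic direction unnecessary; see Example~\ref{ex:mixed}. For conservative equations the exact condition is as follows.

\begin{theorem}\label{thm:cons}
Let $\re P=0$. Then \eqref{eq:system} is observable from the weight $b$ in some time if and only if $b$ is thick and there are $\lambda,\gamma>0$ and $\ell\ge1$ with the following property. Whenever some $\Sigma_{\tau,\lambda}$, $\tau\in\R$, contains a rectangle with sides $\ell$ and $w>0$, the average of $b$ is at least $\gamma$ on every segment of length $\ell/w$ parallel to the side of length $w$.
\end{theorem}

To apply Theorem~\ref{thm:UR} to a weight we use a simple observation. Let $E=\{b>\gamma/2\}$. Wherever $b$ has average at least $\gamma$, the set $E$ has density at least $\gamma/2$. By uniform continuity, $b\ge\gamma/4$ on $E^r$ for some $r>0$.

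The passage to observability is contained in the next lemma. Part (a) is a quantitative form of the wave packet criteria of \cite{RTTT05,DM12}. Part (b) is the usual iteration of an uncertainty relation against an exponentially small remainder \cite{LR95,Mil10,GST20}.

\begin{lemma}\label{lem:LR}
Suppose that $A(\lambda)\ge1$, and that $\|f\|\le A(\lambda)\|bf\|$ whenever $\spec f\subset\Sigma_{\tau,\lambda}$ for some $\tau\in\R$.
\begin{enumerate}[(a)]
\item For all $T>0$ and $u_0\in L_2(\R^2)$,
\[
 \|S_Tu_0\|\le10A(\lambda)\Bigl(T^{-1/2}\|bS_{(\cdot)}u_0\|_{L_2((0,T)\times\R^2)}+\e^{-\lambda T/17}\|u_0\|\Bigr).
\]
\item If $a\in(0,1)$ and $A(\lambda)\le\e^{C_1\lambda^a}$ for all $\lambda\ge1$, then \eqref{eq:obs} holds in every time, with $\Cobs\le\exp(CT^{-a/(1-a)})$ for $T\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $n=\lfloor\lambda T/(6\e)\rfloor$. If $n=0$, the claim is trivial. Otherwise convolve $\1_{[T/6,5T/6]}$ with $n$ copies of the uniform density on $[-T/(6n),T/(6n)]$. The result $\psi$ is supported in $[0,T]$, equals one on $[T/3,2T/3]$, and satisfies $0\le\psi\le1$ and $|\psi^{(n)}|\le(6n/T)^n$. Put
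\[
 v_\tau=\int\e^{\ii\tau t}\psi(t)S_tu_0\,\drm t,\qquad w_\tau=\int\e^{\ii\tau t}\psi^{(n)}(t)S_tu_0\,\drm t .
\]
Integration by parts gives $(P-\ii\tau)^n\hat v_\tau=\hat w_\tau$. The part of $v_\tau$ with frequencies outside $\Sigma_{\tau,\lambda}$ therefore has norm at most $\lambda^{-n}\|w_\tau\|$. With $A=A(\lambda)$ this yields
\[
 \|v_\tau\|\le A\|bv_\tau\|+2A\lambda^{-n}\|w_\tau\| .
\]
We take $L_2$-norms in $\tau$ and use Plancherel's theorem. Since $\|S_tu_0\|$ is nonincreasing, we obtain
\[
 \sqrt{T/3}\,\|S_Tu_0\|\le A\|bS_{(\cdot)}u_0\|_{L_2((0,T)\times\R^2)}+2A\e^{-n}\sqrt T\,\|u_0\| ,
\]
which implies the claim.

(b) Let $\kappa=a/(1-a)$. For $t\le1$ and $B\ge1$ we use (a) in time $t$ with $\lambda=(B/t)^{1/(1-a)}$. Then $\lambda t=B(B/t)^\kappa$, and $10A(\lambda)t^{-1/2}\le\exp(C_2(B/t)^\kappa)$ with $C_2$ independent of $B$. Fix $B$ with $B/17\ge(1+2^{\kappa+1})C_2$.

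Let $T\le1$. Put $m_k=C_2(2^kB/T)^\kappa$ and $N_k=\|S_{2^{-k}T}u_0\|$, and let $O$ be the norm on the right of \eqref{eq:obs}. Applying (a) on the interval $[2^{-k}T,2^{1-k}T]$ gives $N_{k-1}\le\e^{m_k}O+\e^{-2m_{k+1}}N_k$. Hence
\[
 \e^{-2m_k}N_{k-1}\le\e^{-m_k}O+\e^{-2m_{k+1}}N_k,\qquad k\ge1 .
\]
Summing over $k$, we get $N_0\le\e^{2m_1}O\sum_{k\ge1}\e^{-m_k}$, which is the claim. Times $T>1$ follow because $(S_t)$ is a contraction semigroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:suff}]
There are finitely many characteristic directions. By uniform continuity there are therefore $\gamma,L,\varepsilon>0$ such that $b$ has average at least $\gamma$ on every segment of length at least $L$ whose direction is within angle $\varepsilon$ of a characteristic one.

Let $\lambda\ge1$ and $\ell=\Lambda\lambda^{1/m}$, where $\Lambda\ge1$ is large. If $\Sigma_{\tau,\lambda}$ contains a segment of length $s$ with unit direction $e$, then
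\begin{equation}\label{eq:lead}
 |P_m(e)|\,s^m\le C_m\lambda ,
\end{equation}
because all norms on polynomials of degree at most $m$ in one variable are equivalent.

Suppose that $\Sigma_{\tau,\lambda}$ contains a rectangle with sides $\ell$ and $w$. By \eqref{eq:lead}, the direction $e$ of the first side satisfies $|P_m(e)|\le C_m\Lambda^{-m}$. For large $\Lambda$ this forces $e^\perp$ to be within angle $\varepsilon$ of a characteristic direction. If there is no characteristic direction, no such rectangle exists.

The rectangle also contains segments of length $\min\{\ell,w\}$ in every direction. So \eqref{eq:lead} gives $\min\{\ell,w\}\le C_P\lambda^{1/m}$, with $C_P$ depending only on $P$. For large $\Lambda$ it follows that $\ell/w\ge\Lambda/C_P\ge L$.

Thus a fixed superlevel set of $b$ is thick and adapted to every $\Sigma_{\tau,\lambda}$, with this $\ell$ and with a density independent of $\tau$ and $\lambda$. Theorem~\ref{thm:UR} gives $A(\lambda)\le\exp(C\lambda^{1/m})$, and Lemma~\ref{lem:LR}(b) with $a=1/m$ completes the proof.
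\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:nec} and \ref{thm:cons}]
Assume the condition of Theorem~\ref{thm:cons}. Then Theorem~\ref{thm:UR} gives $A(\lambda)<\infty$. Since $\|S_Tu_0\|=\|u_0\|$, the last term in Lemma~\ref{lem:LR}(a) can be absorbed for large $T$. This proves sufficiency.

Conversely, assume \eqref{eq:obs} for a general $P$. Let $\omega\in\mathbb C$ with $\re\omega\ge0$. If $\spec f\subset\{|P-\omega|\le\lambda\}$, then $\|S_tf-\e^{-t\omega}f\|\le t\lambda\|f\|$. Inserting $f$ into \eqref{eq:obs}, we find $\lambda,c>0$ such that
\begin{equation}\label{eq:packet}
 \int b|f|^2\ge\|bf\|^2\ge c\|f\|^2\quad\text{whenever}\quad\spec f\subset\{|P-\omega|\le\lambda\}.
\end{equation}
These constants depend on $\omega$ only through $\re\omega$. Now take $\omega=P(0)$, and apply \eqref{eq:packet} to all translates of one nonzero Schwartz function with spectrum near $0$. This shows that $b$ is thick.

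Next suppose that $\{|P-\omega|\le\lambda\}$ contains a rectangle with sides $\ell$ and $w$ and centre $\zeta_0$. We choose coordinates along its sides. Fix a Schwartz function $\varphi$ on $\R$ of norm one, with spectrum in $[-1/2,1/2]$, and apply \eqref{eq:packet} to
\[
 f(z)=\e^{\ii\zeta_0\cdot z}\sqrt{\ell w}\,\varphi(\ell(x-x_0))\,\varphi(w(y-y_0)).
\]
If $\ell$ is large in terms of $b$ and $c$, uniform continuity gives
\[
 \int b(x_0,y)\,w\,|\varphi(w(y-y_0))|^2\,\drm y\ge c/2\quad\text{for all }x_0,y_0 .
\]
Choose $M$ with $\int_{|t|>M}|\varphi|^2\le c/4$. Then $b$ has average at least $c/(8M\|\varphi\|_\infty^2)$ on every segment of length $2M/w$ in the $y$-direction. If $\ell\ge2M$, half of this bound holds on segments of length $\ell/w$.

With $\omega=\ii\tau$ this proves necessity in Theorem~\ref{thm:cons}. If $P=\omega$ on a line, then for every $\ell$ the set $\{|P-\omega|\le\lambda\}$ contains a thin rectangle of length $\ell$ along this line. This proves Theorem~\ref{thm:nec}.
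\end{proof}

\section{Null-controllability and control costs}\label{sec:cost}
Consider the control system
\begin{equation}\label{eq:control}
 \dot u(t)=-\overline P(D)u(t)+bh(t),\quad t\in(0,T],\quad u(0)=u_0 .
\end{equation}
It is \emph{null-controllable in time $T$} if for every $u_0\in L_2(\R^2)$ there is $h\in L_2((0,T)\times\R^2)$ with $u(T)=0$. The \emph{control cost} $C_T$ is the least constant for which $h$ can always be chosen with norm at most $C_T\|u_0\|$. By Hilbert space duality \cite{DR77}, null-controllability is equivalent to \eqref{eq:obs}, and $C_T$ is the optimal $\Cobs$. Hence all results of Section~\ref{sec:geo} carry over to \eqref{eq:control}.

We now determine the symbols for which thickness alone suffices. Define
\[
 \ell_P(\lambda)=\sup\{\text{length of }\Gamma\colon \Gamma\text{ is a segment in }\Sigma_{\tau,\lambda}\text{ for some }\tau\in\R\}.
\]
This function is nondecreasing and, where it is finite, semialgebraic. By \cite[Volume~II, Appendix~A.2]{Hor83}, either $\ell_P(\lambda)=\infty$ for large $\lambda$, or $\ell_P(\lambda)\sim c\lambda^a$ as $\lambda\to\infty$ for some $c>0$ and some rational $a$. We put $a(P)=\infty$ in the first case and $a(P)=a$ in the second. Since $\Sigma_{0,\lambda}$ contains a disc of radius comparable to $\lambda^{1/m}$ for large $\lambda$, we have $a(P)\ge1/m$.

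\begin{theorem}\label{thm:class}
The system \eqref{eq:control} is null-controllable from every thick weight in every time if and only if $a=a(P)<1$. In this case, for every thick weight there is $C>0$ such that
\[
 C_T\le\exp\bigl(CT^{-a/(1-a)}\bigr)\quad\text{for }T\le1 .
\]
Moreover, there are a thick weight $b_*$ and $c>0$ such that $C_T\ge\exp(cT^{-a/(1-a)})$ for all small $T$.
\end{theorem}
\begin{proof}
Let $a<1$. For $\lambda\ge1$, no $\Sigma_{\tau,\lambda}$ contains a segment of length $\ell=\ell_P(\lambda)+1$, and $\ell\le C\lambda^a$. Theorem~\ref{thm:UR} and Lemma~\ref{lem:LR}(b) give null-controllability and the upper bound.

For the converse and the lower bound, fix a countable dense set $\mathcal E$ of unit vectors. Choose rectangles $K_1,K_2,\dots$ at mutual distance at least $10$. Here $K_i$ has width $2$ in a direction $e_i\in\mathcal E$ and length $i$ in the perpendicular direction, and each element of $\mathcal E$ occurs infinitely often among the $e_i$. The weight $b_*=\min\{1,\operatorname{dist}(\cdot,\bigcup_iK_i)\}$ is thick.

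Assume that \eqref{eq:obs} holds for $b_*$ and some $T\le1$, and let $0<\ell<\ell_P(\lambda)$. By continuity of $P$, some $\Sigma_{\tau,2\lambda}$ contains a rectangle with a side of length $\ell$ in a direction $e\in\mathcal E$. We choose coordinates in which this rectangle is $\{|\xi|\le\ell/2,\ |\eta|\le w/2\}$. Put $n=\lfloor\ell/100\rfloor$. Let $\hat u_0=(1-4\xi^2/\ell^2)^n$ on the rectangle and $\hat u_0=0$ elsewhere. Then
\[
 \|S_Tu_0\|\ge\e^{-2\lambda T}(3/4)^n(\ell w/2)^{1/2}.
\]
For complex $\xi$ with $|\xi|\le\ell$ and real $|\eta|\le w/2$ we have $|P-\ii\tau|\le C_m\lambda$ and $|1-4\xi^2/\ell^2|\le5$. Cauchy's estimate on discs of radius $\ell/2$ therefore gives, for $t\le T$,
\[
 \|S_tu_0\|_{\{|x|\ge1\}}\le\bigl\|\partial_\xi^n(\e^{-tP}\hat u_0)\bigr\|\le n!\,(10/\ell)^n\e^{C_m\lambda T}(\ell w)^{1/2}\le10^{-n}\e^{C_m\lambda T}(\ell w)^{1/2}.
\]
We translate $u_0$ to the centre of $K_i$ and let $i\to\infty$ along the indices with $e_i=e$. In the limit, \eqref{eq:obs} yields $\Cobs\ge2^{-1/2}7^n\e^{-(C_m+2)\lambda T}$. Consequently,
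\[
 \log C_T\ge\ell_P(\lambda)/100-(C_m+2)\lambda T-3\quad\text{for all }\lambda>0 .
\]
If $a\ge1$, the right-hand side is infinite or unbounded in $\lambda$ when $T$ is small, so null-controllability fails. If $a<1$, we take $\lambda=(\varepsilon/T)^{1/(1-a)}$ with $\varepsilon>0$ small and obtain the lower bound.
\end{proof}

\begin{example}\label{ex:mixed}
Let $P=\ii(\xi^2+\eta^4)$. This symbol has a characteristic direction, and its sets $\Sigma_{\tau,\lambda}$ have diameters that are unbounded in $\tau$. Along any line parametrized by arc length, either the second derivative of $\xi^2+\eta^4$ is at least $1$, or its quartic coefficient is at least $1/4$. Hence $\ell_P(\lambda)\le C\lambda^{1/2}$ for $\lambda\ge1$, and the $\xi$-axis shows that $a(P)=1/2$. Thus every thick weight gives null-controllability, at cost at most $\e^{C/T}$ for $T\le1$.
\end{example}

\end{document}
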